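\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{alphathm}{Theorem}
\renewcommand{\thealphathm}{\Alph{alphathm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{alphadef}[alphathm]{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\Ws}{$\mathrm{W}^*$}
\newcommand{\Cs}{$\mathrm{C}^*$}
\newcommand{\IIone}{$\mathrm{II}_1$}

\title[$\mathrm{W}^*$-bundles without property Gamma]{Traces and projections in $\mathrm{W}^*$-bundles without property Gamma}
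\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that for every \IIone{} factor $M$ and every compact Hausdorff space $X$, the trivial \Ws-bundle $C_\sigma(X,M)$ has real rank zero, stable rank one and strict comparison, and that all its traces come from measures on $X$. This settles the trace problem for trivial bundles, as well as the real rank question recorded by Farah and Vaccaro. Our starting point is Mommaerts' uniform spectral gap, which we show forces a positive answer to the trace problem. The finer structure is obtained from a second local property of bundles. It also holds for all locally trivial bundles of \IIone{} factors, and for arbitrary bundles of \IIone{} factors over finite dimensional spaces.
\end{abstract}
\maketitle

\section{Introduction}
Ozawa's \Ws-bundles \cite{Oz} are continuous families of tracial von Neumann algebras. Together with the more general tracially complete \Cs-algebras of \cite{TC}, they are used to carry von Neumann algebraic arguments over to \Cs-algebras with many traces. The basic example is the trivial bundle
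\begin{equation}
C_\sigma(X,M)=\{f\colon X\to M\mid f\text{ is norm-bounded and $\|\cdot\|_2$-continuous}\},
\end{equation}
where $X$ is compact Hausdorff and $(M,\tau)$ is a tracial von Neumann algebra.

A \IIone{} factor has real rank zero and stable rank one, its trace is unique, and this trace determines the order on projections. One would like to know which bundles of \IIone{} factors inherit these properties. For uniqueness of the trace this is the \emph{trace problem} \cite[Question 1.1]{TC} (see also \cite{STW}). For a bundle, it asks whether every tracial state is an average of the traces of the fibres.

The answers are positive for algebras with complemented partitions of unity (CPoU), and in particular for trivial bundles whose fibre has property Gamma. Comparison of projections was proved in \cite{TC}, the trace problem was solved by Evington \cite{Ev}, and real rank zero and stable rank one are due to Evington and Tikuisis \cite{ET}. CPoU patches fibrewise solutions together using approximately central projections.

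Much less is known for full fibres. Farah and Vaccaro \cite{FV} solved the trace problem for $C_\sigma(X,M)$ when $\dim X\le1$. They obtained comparison of projections when $\dim X\le 1$, and when $\dim X<\infty$ and $M$ has $L\mathbb F_\infty$ as a tensor factor. Their method uses connectivity properties of unitary groups, about which more is now known \cite{Je}, and a selection theorem that requires finite dimension. They record as open whether $C_\sigma(X,M)$ always has real rank zero. As far as we are aware, this was unknown even for $C_\sigma([0,1],L\mathbb F_2)$. We answer these questions with no restriction on $X$ or $M$.

\begin{alphathm}[See Theorem \ref{thm:main}]\label{thm:A}
Let $(M,\tau)$ be a \IIone{} factor, $X$ a compact Hausdorff space and $\M=C_\sigma(X,M)$.
\begin{enumerate}[(i)]
\item Every tracial state on $\M$, and indeed every normalised $2$-quasitrace, has the form $a\mapsto\int_X\tau(a(x))\,d\mu(x)$ for a Radon probability measure $\mu$.
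\item $\M$ has real rank zero, stable rank one and strict comparison.
\item Projections in matrix algebras over $\M$ are compared by their fibrewise traces, and $K_0(\M)\cong C(X,\R)$ as ordered groups.
\end{enumerate}
\end{alphathm}

We start from an idea of Mommaerts \cite{Mo}. In a trivial bundle with full fibre, a single finite set of sections witnesses spectral gap in all fibres at once, and this uniform property is local. In \cite{Mo} it serves as an obstruction to local triviality. It also shows why central sequences cannot prove Theorem \ref{thm:A}: over a connected space such a bundle has no non-trivial approximately central projections, by \cite[Proposition 3.4]{Mo}.

We show that for the trace problem the uniform gap can take the place of CPoU. It lets us approximate elements of trace zero by sums of commutators with a \emph{fixed} finite set of unitaries. The approximation problem is then convex, so ordinary partitions of unity are enough to patch its solutions.

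\begin{alphathm}[See Theorem \ref{thm:gap} and Corollary \ref{cor:gap}]\label{thm:B}
The trace problem has a positive answer for every factorial \Ws-bundle with uniform spectral gap. In particular this holds for locally trivial bundles with full fibres, and for the tracial completion of $C^*(\Gamma)$ whenever $\Gamma$ is a countable group with property \textup{(T)}.
\end{alphathm}

Together with \cite{Ev}, this already solves the trace problem for trivial bundles. To construct projections we follow the same scheme a second time. We make a property of the fibres uniform, verify it for trivial bundles using constant sections, and prove that it is local. This time the property is not spectral gap but the following.

\begin{alphadef}[See Definition \ref{def:small}]
A \Ws-bundle $\M$ has \emph{uniformly small kernels} if for every norm-compact $K\subseteq\M_\sa$ and all $\varepsilon,\delta>0$ there is $b\in\M_\sa$ with $\|b\|\le\delta$ such that, for every $a\in K$, the kernel projection of $a+b$ has trace less than $\varepsilon$ in every fibre.
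\end{alphadef}

The idea of regularising a compact family in a \IIone{} factor by one perturbation appears in work of Jekel \cite{Je}, who uses Popa's approximately free unitaries \cite{Po}. We use random phases instead, combined with Herman's subharmonicity trick \cite{He}. The argument reaches well beyond trivial bundles.

\begin{alphathm}[See Theorem \ref{thm:main}]\label{thm:D}
The conclusions of Theorem \ref{thm:A} hold for every \Ws-bundle of \IIone{} factors that is locally trivial, or whose base has finite covering dimension (more generally, property C).
\end{alphathm}

\emph{Outline.} Section \ref{sec:prelim} fixes notation and recalls uniform spectral gap. Theorem \ref{thm:B} is proved in Section \ref{sec:gap}. In Section \ref{sec:small} we show that having uniformly small kernels is a local property and derive its consequences. In Section \ref{sec:trivial} we verify it for trivial bundles and for certain subtrivial bundles and tensor products, and deduce Theorems \ref{thm:A} and \ref{thm:D}. No separability is assumed.

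\section{Preliminaries}\label{sec:prelim}
\subsection{\Ws-bundles}
A \emph{\Ws-bundle} over a compact Hausdorff space $X$ consists of a unital \Cs-algebra $\M$, a unital central copy of $C(X)$, and a faithful tracial conditional expectation $E\colon\M\to C(X)$, subject to a completeness axiom. To state it, put
\[
\tau_x(a)=E(a)(x),\qquad \|a\|_{2,x}=\tau_x(a^*a)^{1/2},\qquad \|a\|_{2,X}=\sup_{x\in X}\|a\|_{2,x}.
\]
The axiom is that the unit ball of $\M$ is $\|\cdot\|_{2,X}$-complete.

Let $\pi_x$ be the GNS representation of $\tau_x$. The \emph{fibre} $\M_x=\pi_x(\M)$ is a von Neumann algebra (\cite[Theorem 11]{Oz}, \cite[Theorem 3.2.9]{EvT}). The bundle is \emph{factorial} if each fibre is a factor. We freely use that $x\mapsto\|a\|_{2,x}$ is continuous, that $\pi_x(f)=f(x)1$ for $f\in C(X)$, and that $\|a\|=\sup_x\|\pi_x(a)\|$.

For closed $Y\subseteq X$, the \emph{restriction} $\M|_Y=\M/\bigcap_{y\in Y}\ker\pi_y$ is a \Ws-bundle over $Y$ with fibres $\M_y$. One calls $\M$ \emph{locally trivial} if each point has a closed neighbourhood over which the restriction is isomorphic to a trivial bundle \cite{EP}. A family $(N_x)_{x\in X}$ of unital von Neumann subalgebras of $M$ determines the \emph{subtrivial} bundle of all $f\in C_\sigma(X,M)$ with $f(x)\in N_x$ for every $x$.

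\subsection{Tracially complete \Cs-algebras}
A \emph{tracially complete \Cs-algebra} \cite{TC} is a unital \Cs-algebra $\M$ with a non-empty compact convex set $T$ of tracial states, such that $\|a\|_{2,T}=\sup_{\rho\in T}\rho(a^*a)^{1/2}$ is a norm in which the unit ball is complete. It is \emph{factorial} if $T$ is a face of the set $T(\M)$ of all tracial states. Both notions pass to matrix algebras. The trace problem asks whether $T=T(\M)$ in the factorial case.

A \Ws-bundle is tracially complete for $T=\{\mu\circ E\mid\mu\in\mathrm{Prob}(X)\}$, and the two meanings of factoriality agree \cite[Proposition 3.6]{TC}. A unital \Cs-algebra $A$ with $T(A)\neq\emptyset$ has a \emph{tracial completion} with respect to $T(A)$. It is factorial, and the image of the unit ball of $A$ is dense in its unit ball \cite[Section 3]{TC}.

On norm-bounded sets, multiplication is $\|\cdot\|_{2,T}$-continuous. By polynomial approximation, so is continuous functional calculus of self-adjoint elements.

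We extend each $\rho\in T$ to $(\M\otimes\K)_+$ without normalising, and write $d_\rho(a)=\lim_n\rho(a^{1/n})$. By \emph{strict comparison} we mean that $a$ is Cuntz subequivalent to $b$, written $a\precsim b$, whenever $d_\rho(a)<d_\rho(b)$ for all $\rho\in T$. The term is also used for almost unperforation of the Cuntz semigroup, and we will prove both.

Recall from \cite{BP} that $\M$ has \emph{real rank zero} if the invertible self-adjoint elements are norm-dense in $\M_\sa$. In that case matrix algebras over $\M$ have real rank zero, and self-adjoint elements of finite spectrum are dense in $\M_\sa$. Moreover, every $\sigma$-unital hereditary subalgebra of $\M\otimes\K$ has an increasing sequence of projections as an approximate unit.

\subsection{Uniform spectral gap}
The following is the strong form of the property studied in \cite{Mo}, written in homogeneous form.

\begin{definition}[{\cite[Remark 4.9]{Mo}}]
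A factorial \Ws-bundle $\M$ over $X$ has \emph{uniform spectral gap} if there are unitaries $u_1,\dots,u_n\in\M$ and $C>0$ such that $\|a-E(a)\|_{2,X}\le C\max_i\|[u_i,a]\|_{2,X}$ for all $a\in\M$.
\end{definition}

As in \cite[Proposition 3.8]{Mo}, this inequality localises. Apply it to $fa$, where $f\in C(X,[0,1])$ has $f(x)=1$, and shrink the support of $f$ to $x$. This gives the equivalent condition
\begin{equation}\label{eq:gap}
\|a-\tau_x(a)1\|_{2,x}\le C\max_i\|[u_i,a]\|_{2,x},\qquad a\in\M,\ x\in X.
\end{equation}

\begin{example}\label{ex:gap}
Both of the following examples come from \cite{Mo}.
\begin{enumerate}[(i)]
\item A full \IIone{} factor $M$ has spectral gap by Connes' theorem \cite[Theorem 2.1]{Co} (see also \cite{Ma}). Constant sections then give \eqref{eq:gap} for $C_\sigma(X,M)$. For a locally trivial bundle with full fibres, cover $X$ by finitely many closed trivialising sets, lift these sections to $\M$, and write each lift as a linear combination of unitaries. The resulting finite set of unitaries satisfies \eqref{eq:gap} for some $C$; compare \cite[Proposition 3.11]{Mo}.
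\item If $\Gamma$ is a countable group with property (T), the tracial completion of $C^*(\Gamma)$ is a factorial \Ws-bundle, and a Kazhdan set satisfies \eqref{eq:gap}. This is the inequality proved in \cite[Example 3.10]{Mo}.
\end{enumerate}
\end{example}

\section{Traces on \Ws-bundles with uniform spectral gap}\label{sec:gap}
For a single factor or group action, it is classical that spectral gap gives uniqueness of the invariant state; see \cite{Co,Ro}. That argument uses the predual, which a bundle does not have. We therefore convert it into an operator inequality in each fibre, and then select solutions continuously.

Given a unital \Cs-algebra $A$ and $R>0$, let $B_R(A)$ be the set of $n$-tuples of self-adjoint elements of $A$ of norm at most $R$. Once unitaries $u_1,\dots,u_n\in A$ have been specified, we write
\[
Lb=\sum_{i=1}^n(u_ib_iu_i^*-b_i),\qquad b=(b_1,\dots,b_n)\in B_R(A).
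\]

\begin{lemma}\label{lem:fibre}
Let $(N,\tau)$ be a tracial von Neumann algebra with unitaries $u_1,\dots,u_n$ such that $\|y-\tau(y)1\|_2\le C\max_i\|[u_i,y]\|_2$ for all $y\in N$. Let $a\in N$ be a self-adjoint contraction with $\tau(a)=0$. Then for every $R>0$ there is $b\in B_R(N)$ with $a-Lb\le (C^2/R)1$.
\end{lemma}
\begin{proof}
Let $h\in N_+$ with $\tau(h)=1$. Put $\gamma=\sum_i\|u_i^*hu_i-h\|_1$ and $\lambda=\tau(h^{1/2})\le1$. The Powers--St\o rmer inequality gives $\|[u_i,h^{1/2}]\|_2^2\le\gamma$. Hence
\[
\tau(ha)=\tau((h-\lambda^2)a)\le\|h^{1/2}-\lambda\|_2\,\|h^{1/2}+\lambda\|_2\le2C\sqrt\gamma.
\]
Since $\tau(h\,Lb)=\sum_i\tau((u_i^*hu_i-h)b_i)$, it follows that
\[
\min_{b\in B_R(N)}\tau(h(a-Lb))=\tau(ha)-R\gamma\le 2C\sqrt\gamma-R\gamma\le C^2/R.
\]
The expression $\tau(h(a-Lb))$ is affine in each variable, and is weak$^*$-continuous in $b$ on the weak$^*$-compact convex set $B_R(N)$. By the minimax theorem, a single $b$ satisfies $\tau(h(a-Lb))\le C^2/R$ for all $h$. This is the required inequality.
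\end{proof}

Operator inequalities are not stable under small $2$-norm perturbations. However, if an exact solution exists, then every approximate solution can be corrected by a small $2$-norm change. The proof uses the trace-kernel ideal in the manner of \cite{KR}.

\begin{lemma}\label{lem:correct}
For $n\in\mathbb N$ and $R,\varepsilon,\eta>0$ there is $\theta>0$ with the following property. Let $(N,\tau)$ be a tracial von Neumann algebra with unitaries $u_1,\dots,u_n$, let $a\in N$ be a self-adjoint contraction, and let $b,c\in B_R(N)$ satisfy
\[
\|(a-Lb-\varepsilon)_+\|_2<\theta\qquad\text{and}\qquad a-Lc\le\varepsilon.
\]
Then there is $b'\in B_R(N)$ with $a-Lb'\le\varepsilon+\eta$ and $\max_i\|b_i'-b_i\|_2<\eta$.
\end{lemma}
\begin{proof}
Suppose not, and take a counterexample in $N_k$ for each $\theta=1/k$. Let $A=\prod_kN_k$, and let $J$ be the closed ideal of sequences that tend to zero in $2$-norm. The counterexamples assemble into $u_i,a\in A$ and $b,c\in B_R(A)$ such that $a-Lc\le\varepsilon$ and $d:=(a-Lb-\varepsilon)_+\in J$.

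Let $(e_\lambda)$ be an approximate unit of $J$ that is quasicentral in $A$ \cite{Ar}. Suppressing $\lambda$, put
\[
r=e_\lambda^{1/2},\qquad s=(1-e_\lambda)^{1/2},\qquad b_i'=sb_is+rc_ir.
\]
As $s^2+r^2=1$, we have $b'\in B_R(A)$. As $r,1-s\in J$, we have $b_i'-b_i\in J$. Both $r$ and $s$ asymptotically commute in norm with every element of $A$. So the norm distance from $a-Lb'$ to the left-hand side of
\[
s(a-Lb)s+r(a-Lc)r\le \varepsilon+sds
\]
tends to zero. Also $\|sds\|\to0$. Fix $\lambda$ for which $a-Lb'\le\varepsilon+\eta$. For large $k$, the $k$th coordinate of $b'$ contradicts the choice of the $k$th counterexample.
\end{proof}

\begin{theorem}\label{thm:gap}
Let $\M$ be a \Ws-bundle over $X$ with unitaries $u_1,\dots,u_n$ satisfying \eqref{eq:gap}. For every self-adjoint contraction $a\in\M$ with $E(a)=0$ and every $R>0$, there is $b\in B_R(\M)$ such that
\begin{equation}\label{eq:global}
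a-Lb\le (2C^2/R)1.
\end{equation}
Consequently, every state $\varphi$ on $\M$ that is invariant under conjugation by $u_1,\dots,u_n$ satisfies $\varphi=\varphi\circ E$.
\end{theorem}
\begin{proof}
We use successive approximation, as in Michael's convex selection theorem \cite{Mi}. Set $\varepsilon_1=C^2/R$, $\eta_k=2^{-k}\varepsilon_1$ and $\varepsilon_{k+1}=\varepsilon_k+\eta_k$, so that $\varepsilon_k\to2C^2/R$. Choose $\theta_k\le1/k$ as in Lemma \ref{lem:correct} for $(n,R,\varepsilon_k,\eta_k)$. By \eqref{eq:gap} and Lemma \ref{lem:fibre}, each fibre contains a tuple $c^x\in B_R(\M_x)$ with $\pi_x(a)-Lc^x\le\varepsilon_1$.

We construct $b^{(k)}\in B_R(\M)$ such that for all $y\in X$,
\begin{align}
\|(a-Lb^{(k)}-\varepsilon_k)_+\|_{2,y}&<\theta_k,\label{eq:it1}\\
\max_i\|b^{(k)}_i-b^{(k-1)}_i\|_{2,y}&<\eta_{k-1}\qquad(\text{if }k\ge2).\label{eq:it2}
\end{align}
Suppose the earlier tuples have been constructed, and fix $x\in X$. If $k=1$, let $b^x\in B_R(\M)$ be a lift of $c^x$. If $k\ge2$, apply Lemma \ref{lem:correct} in $\M_x$ to $\pi_x(b^{(k-1)})$ and $c^x$, with parameters $\varepsilon_{k-1}$ and $\eta_{k-1}$, and let $b^x\in B_R(\M)$ be a lift of the result. In either case $b^x$ satisfies the conditions required of $b^{(k)}$ at $y=x$. By continuity it satisfies them on an open neighbourhood $U_x$ of $x$.

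Take a partition of unity $(f_j)$ subordinate to a finite subcover $(U_{x_j})$, and set $b^{(k)}=\sum_jf_jb^{x_j}$. In the fibre at $y$, this is a convex combination of tuples that satisfy \eqref{eq:it1} and \eqref{eq:it2} at $y$. Both conditions are convex, because $L$ is linear and $h\mapsto\tau_y((h_+)^2)$ is convex on self-adjoint elements. This completes the construction.

By \eqref{eq:it2} and completeness, $b^{(k)}$ converges in $\|\cdot\|_{2,X}$ to some $b\in B_R(\M)$. By \eqref{eq:it1}, $\|(a-Lb-2C^2/R)_+\|_{2,X}=0$, which proves \eqref{eq:global}.

An invariant state $\varphi$ vanishes on $Lb$, so $\varphi(a)\le2C^2/R$ for every $R$. The same holds for $-a$, so $\varphi(a)=0$. Thus $\varphi$ vanishes on $\ker E$, that is, $\varphi=\varphi\circ E$.
\end{proof}

Tracial states are invariant under all unitary conjugations, so we obtain Theorem \ref{thm:B}.

\begin{corollary}\label{cor:gap}
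If $\M$ has uniform spectral gap, then every tracial state on $\M$ equals $\mu\circ E$ for some $\mu\in\mathrm{Prob}(X)$. This applies to all the bundles in Example \ref{ex:gap}.
\end{corollary}

\section{A notion of small kernels for \Ws-bundles}\label{sec:small}
We give the definition for a general tracially complete \Cs-algebra $(\M,T)$. For $t>0$ let $\chi_t(s)=\max\{0,1-|s|/t\}$. For $a\in\M_\sa$ and $\rho\in T$ put
\[
\nu_\rho(a)=\inf_{t>0}\rho(\chi_t(a))=\lim_{t\downarrow0}\rho(\chi_t(a)).
\]
This is the trace of the kernel projection of $a$ in the GNS representation $\pi_\rho$. As an infimum of continuous functions, $\nu_\rho(a)$ is jointly upper semicontinuous in $(\rho,a)$. This holds for the norm topology on $\M_\sa$, and for the $\|\cdot\|_{2,T}$-topology on bounded subsets.

\begin{definition}\label{def:small}
We say that $(\M,T)$ has \emph{uniformly small kernels} if for every norm-compact $K\subseteq\M_\sa$ and all $\varepsilon,\delta>0$ there is $b\in\M_\sa$ with $\|b\|\le\delta$ and
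\[
\nu_\rho(a+b)<\varepsilon,\qquad a\in K,\ \rho\in T.
\]
\end{definition}

\begin{remark}\label{rem:stable}
For a \Ws-bundle write $\nu_x=\nu_{\tau_x}$. The number $\nu_x(a)$ depends only on $\pi_x(a)$. Since $\nu_{\mu\circ E}(a)=\int\nu_x(a)\,d\mu(x)$, it suffices to check Definition \ref{def:small} on the traces $\tau_x$.

Upper semicontinuity and compactness also give the following stability. Suppose that $\nu_x(a)<\varepsilon$ for all $a$ in a norm-compact set $K$ and all $x$ in a closed set $Y$. Then there are $\eta>0$ and an open set $U\supseteq Y$ such that $\nu_x(a+c)<\varepsilon$ for all $a\in K$, $x\in U$ and $c\in\M_\sa$ with $\|c\|\le\eta$.
\end{remark}

The first result is the counterpart of \cite[Proposition 3.11]{Mo}.

\begin{proposition}\label{prop:local}
Let $\M$ be a \Ws-bundle over $X$. If every point has a closed neighbourhood $Y$ such that $\M|_Y$ has uniformly small kernels, then $\M$ has uniformly small kernels.
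\end{proposition}
\begin{proof}
Cover $X$ by finitely many such sets $Y_1,\dots,Y_m$, and fix $K,\varepsilon,\delta$. Suppose $b_1,\dots,b_{j-1}$ have been chosen so that $\nu_x<\varepsilon$ on $K_j:=K+b_1+\dots+b_{j-1}$ for all $x\in Y_1\cup\dots\cup Y_{j-1}$. Let $\eta\le\delta/m$ be given by Remark \ref{rem:stable} for these sets. Apply the hypothesis to the image of $K_j$ in $\M|_{Y_j}$ and lift. This gives $b_j\in\M_\sa$ with $\|b_j\|\le\eta$ such that $\nu_x<\varepsilon$ on $K_j+b_j$ for $x\in Y_j$. By the choice of $\eta$, the same holds for $x\in Y_1\cup\dots\cup Y_{j-1}$. After $m$ steps, $b=b_1+\dots+b_m$ is as required.
\end{proof}

Over many spaces it is even enough to look at the fibres. A space $X$ has \emph{property C} \cite{AG} if for every sequence $(\mathcal U_k)$ of open covers there are families $\mathcal V_k$ of pairwise disjoint open sets such that each member of $\mathcal V_k$ lies in a member of $\mathcal U_k$, and $\bigcup_k\mathcal V_k$ covers $X$. Compact Hausdorff spaces of finite covering dimension have property C, as do countable dimensional metrisable spaces. The next argument is in the spirit of Uspenskij's selection theorem \cite{Us}.

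\begin{proposition}\label{prop:C}
Let $\M$ be a \Ws-bundle over a space $X$ with property C. If every fibre, regarded as a bundle over a point, has uniformly small kernels, then so does $\M$.
\end{proposition}
\begin{proof}
Fix $K,\varepsilon,\delta$, and set $K_1=K$ and $\delta_1=\delta/2$. Given a norm-compact set $K_k$ and $\delta_k>0$, apply the hypothesis to each $\pi_x(K_k)$ and lift the perturbations to $\M$. By Remark \ref{rem:stable} and compactness of $X$, we obtain a finite set $F_k\subseteq\M_\sa$ of elements of norm at most $\delta_k$, an open cover $(U_{k,d})_{d\in F_k}$ of $X$, and $0<\delta_{k+1}\le\delta_k/2$, such that
\begin{equation}\label{eq:level}
\nu_x(a+d+c)<\varepsilon
\end{equation}
whenever $a\in K_k$, $d\in F_k$, $x\in U_{k,d}$, and $c\in\M_\sa$ has $\|c\|\le2\delta_{k+1}$. Continue the recursion with the compact set $K_{k+1}=K_k+[0,1]\cdot F_k$.

Apply property C to these covers. By compactness we may assume that the families $\mathcal V_k$ are finite and that only finitely many are non-empty. For $V\in\mathcal V_k$ choose $d_{k,V}\in F_k$ with $V\subseteq U_{k,d_{k,V}}$. Choose $f_{k,V}\in C(X,[0,1])$ vanishing off $V$, in such a way that the sets $\{f_{k,V}=1\}$ cover $X$. Put
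\[
b_k=\sum_{V\in\mathcal V_k}f_{k,V}\,d_{k,V},\qquad b=\sum_kb_k.
\]
The members of $\mathcal V_k$ are disjoint, so $\pi_x(b_k)\in\pi_x([0,1]\cdot F_k)$ for all $x$. Hence $\|b_k\|\le\delta_k$ and $\|b\|\le\delta$.

Let $a\in K$ and $x\in X$, and pick $k,V$ with $f_{k,V}(x)=1$. Then
\[
\pi_x\Big(a+\sum_{j<k}b_j\Big)\in\pi_x(K_k),\qquad \pi_x(b_k)=\pi_x(d_{k,V}),\qquad\Big\|\sum_{j>k}b_j\Big\|\le2\delta_{k+1}.
\]
So $\nu_x(a+b)<\varepsilon$ by \eqref{eq:level}.
\end{proof}

We turn to the consequences of Definition \ref{def:small}.

\begin{proposition}\label{prop:rr0}
Suppose that $(\M,T)$ has uniformly small kernels.
\begin{enumerate}[(i)]
\item For every norm-compact $K\subseteq\M_\sa$ and $\delta>0$ there is $b\in\M_\sa$ with $\|b\|\le\delta$ and $\nu_\rho(a+b)=0$ for all $a\in K$ and $\rho\in T$.
\item If $h\in\M_\sa$ and $\nu_\rho(h)=0$ for all $\rho\in T$, there is a self-adjoint unitary $v\in\M$ with $vh=hv=|h|$.
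\item $\M$ has real rank zero.
\item If $\M$ is a \Ws-bundle over $X$, every $f\in C(X,[0,1])$ equals $E(p)$ for some projection $p\in\M$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) The set $B=\{b\in\M_\sa\mid\|b\|\le\delta\}$ is complete for $\|\cdot\|_{2,T}$. Let $G_m$ consist of those $b\in B$ with $\nu_\rho(a+b)<1/m$ for all $(a,\rho)\in K\times T$. It is open, by upper semicontinuity and compactness of $K\times T$. It is also dense: given $b\in B$ and $0<\eta<1$, apply Definition \ref{def:small} to $K+(1-\eta)b$ with norm bound $\eta\delta$. By Baire's theorem, $\bigcap_mG_m\ne\emptyset$.

(ii) Dini's theorem gives $\sup_{\rho\in T}\rho(\chi_t(h))\to0$, and hence $\|\chi_t(h)\|_{2,T}\to0$, as $t\downarrow0$. Let $g_t(s)=\max\{-1,\min\{1,s/t\}\}$. For $t'\le t$ we have
\[
|g_t-g_{t'}|\le\chi_t,\qquad 0\le 1-g_t^2\le2\chi_t,\qquad \big|\,sg_t(s)-|s|\,\big|\le t.
\]
By the first inequality, $g_t(h)$ converges in $\|\cdot\|_{2,T}$ to a self-adjoint $v\in\M$. The other two give $v^2=1$ and $vh=hv=|h|$.

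(iii) Given $a\in\M_\sa$ and $\delta>0$, apply (i) to $K=\{a\}$ and then (ii) to $h=a+b$. The element $h+\delta v=v(|h|+\delta)$ is self-adjoint, invertible, and within $2\delta$ of $a$.

(iv) Apply (i) to $K=[-1,1]\cdot1$ and $\delta=1$. We obtain a self-adjoint contraction $h$ whose spectral measure $\mu_x$ with respect to $\tau_x$ has no atoms, for every $x$. As $x\mapsto\mu_x$ is weak$^*$-continuous, $\Phi(x,s)=\mu_x([-1,s])$ is then continuous on $X\times[-1,1]$. Let $h'$ be the image of $\Phi$ under the $*$-homomorphism $C(X\times[-1,1])\to\M$ determined by $C(X)$ and $h$. Then $\pi_x(h')=\Phi(x,\pi_x(h))$ is uniformly distributed on $[0,1]$. So (ii) applies to $f-h'$, and the projection $p=(1+v)/2$ satisfies $\tau_x(p)=f(x)$.
\end{proof}

Real rank zero allows us to run the exhaustion argument of Murray and von Neumann uniformly over $T$. Projections in tracial completions have recently been used to obtain property Gamma in the nuclear setting \cite{OAI,EHSSTW}, and we claim no priority for this step.

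\begin{proposition}\label{prop:comparison}
Let $(\M,T)$ be factorial and of real rank zero. Let $p,q$ be projections in a matrix algebra over $\M$ with $\rho(p)\le\rho(q)$ for all $\rho\in T$. Then there is $v$ with $v^*v=p$ and $vv^*\le q$. If $\rho(p)=\rho(q)$ for all $\rho\in T$, then $vv^*=q$.
\end{proposition}
\begin{proof}
Replacing $\M$ by a matrix algebra, we may assume $p,q\in\M$. Fix $\eta>0$.

\emph{Step 1. For projections $e,f\in\M$ and a contraction $w\in\M$, there is a partial isometry $v$ with $v^*v\le e$, $vv^*\le f$ and $\|fw(e-v^*v)\|^2\le\eta$.}

Put $y=fwe$ and $k=(y^*y-\eta/2)_+$. Choose a projection $e_0\in\overline{k\M k}$ with $\|(1-e_0)k(1-e_0)\|\le\eta/2$. Then $e_0\le e$ and $\|y(1-e_0)\|^2\le\eta$. Since $e_0$ lies under the support projection of $k$, we also have $e_0y^*ye_0\ge(\eta/2)e_0$. Take $v=ye_0(e_0y^*ye_0)^{-1/2}$, with the inverse computed in $e_0\M e_0$. Then $v^*v=e_0$ and $fv=v$.

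\emph{Step 2. There is a partial isometry $v$ with $v^*v\le p$, $vv^*\le q$ and $\rho(v^*v)\ge\rho(p)/2-\eta$ for all $\rho\in T$.}

Let $\rho\in T$, and let $z$ be a non-zero central projection of $\pi_\rho(\M)''$. Since $T$ is a face, the trace $\rho(z\pi_\rho(\cdot))/\rho(z)$ belongs to $T$. Thus $\rho(z\pi_\rho(p))\le\rho(z\pi_\rho(q))$ for all such $z$, and so $\pi_\rho(p)\precsim\pi_\rho(q)$ in $\pi_\rho(\M)''$. By Kaplansky's density theorem there is a contraction $w\in\M$ with
\begin{equation}\label{eq:witness}
\|qwp\|_{2,\rho}^2>\rho(p)-\eta.
\end{equation}
This is an open condition on $\rho$. Hence there are contractions $w_1,\dots,w_m$ such that each $\rho\in T$ satisfies \eqref{eq:witness} for some $w=w_i$.

Start with $p_0=p$ and $q_0=q$. For $i=1,\dots,m$, let $v_i$ be given by Step 1 for $(p_{i-1},q_{i-1},w_i)$, and put $p_i=p_{i-1}-v_i^*v_i$ and $q_i=q_{i-1}-v_iv_i^*$. Then $v=\sum_iv_i$ satisfies $v^*v=p-p_m$ and $vv^*=q-q_m$, and $\|q_mw_ip_m\|^2\le\eta$ for all $i$. Given $\rho$, take $w=w_i$ as in \eqref{eq:witness}. Then
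\begin{align*}
\rho(p)-\eta&<\|q_mwp_m\|_{2,\rho}^2+\|(q-q_m)wp_m\|_{2,\rho}^2+\|qw(p-p_m)\|_{2,\rho}^2\\
&\le\eta+2\rho(v^*v).
\end{align*}

\emph{Step 3.} The remainders $p-v^*v$ and $q-vv^*$ again satisfy the hypothesis. Repeat Step 2 on successive remainders, with $\eta=2^{-j}$ in round $j$. Let $V_j$ be the sum of the partial isometries from the first $j$ rounds, which is again a partial isometry. The numbers $r_j=\sup_\rho\rho(p-V_j^*V_j)$ satisfy $r_j\le r_{j-1}/2+2^{-j}$, so $r_j\to0$. Since $\|V_l-V_j\|_{2,T}^2\le r_j$ for $l\ge j$, the $V_j$ converge to some $v\in\M$. It satisfies $v^*v=p$ and $qv=v$. If $p$ and $q$ agree on $T$, then $\|q-vv^*\|_{2,T}=0$.
\end{proof}

\begin{theorem}\label{thm:structure}
Let $(\M,T)$ be factorial with uniformly small kernels.
\begin{enumerate}[(i)]
\item $\M$ has real rank zero and stable rank one, and projections over $\M$ are compared by $T$ as in Proposition \ref{prop:comparison}.
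\item Every normalised $2$-quasitrace on $\M$ belongs to $T$. In particular $T(\M)=T$.
\item $\M$ has strict comparison, and its Cuntz semigroup is almost unperforated.
\item If $\M$ is a \Ws-bundle over $X$, then $E$ induces an isomorphism of ordered groups $K_0(\M)\cong C(X,\R)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) By Propositions \ref{prop:rr0} and \ref{prop:comparison}, only stable rank one remains. Let $y\in\M$ be a contraction, and apply Step 1 above with $e=f=1$ and $w=y$. Then $\|y-ye_0\|\le\sqrt\eta$ and $ye_0=v|ye_0|$, where $|ye_0|$ is invertible in $e_0\M e_0$. The projections $1-v^*v$ and $1-vv^*$ agree on $T$, so $v$ extends to a unitary $V$. The element $V(|ye_0|+\eta(1-e_0))$ is invertible and within $\sqrt\eta+\eta$ of $y$.

(ii) Let $\sigma$ be a normalised $2$-quasitrace. It is norm-continuous and linear on commutative subalgebras, and it extends to all matrix algebras \cite{BH}. By real rank zero, it suffices to show that $\sigma$ agrees with some $\rho\in T$ on the set $\mathcal P$ of projections of $\M$.

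The restrictions of elements of $T$ form a compact convex subset of $\R^{\mathcal P}$. If $\sigma|_{\mathcal P}$ is not in this set, the Hahn--Banach theorem gives $p_1,\dots,p_m\in\mathcal P$ and $\lambda_1,\dots,\lambda_m\in\R$ with
\[
\sum_j\lambda_j\sigma(p_j)>\max_{\rho\in T}\sum_j\lambda_j\rho(p_j).
\]
Replacing $(\lambda_j,p_j)$ by $(-\lambda_j,1-p_j)$ where necessary, we may assume $\lambda_j\ge0$. After perturbing and rescaling, we may assume that the $\lambda_j$ are positive integers and that an integer $l$ lies strictly between the two sides. Proposition \ref{prop:comparison} gives $\bigoplus_jp_j^{\oplus\lambda_j}\precsim1^{\oplus l}$. Hence $\sum_j\lambda_j\sigma(p_j)\le l$, a contradiction.

(iii) Let $a,b\in(\M\otimes\K)_+$. By real rank zero, their Cuntz classes are suprema of increasing sequences $([p_j])$ and $([q_k])$ of classes of projections over $\M$. Fix $j$. If $d_\rho(a)<d_\rho(b)$ on $T$, then $\rho(p_j)<\sup_k\rho(q_k)$ on $T$. By compactness, one $k$ satisfies $\rho(p_j)<\rho(q_k)$ for all $\rho$. If instead $(n+1)[a]\le n[b]$, then $(n+1)[p_j]\le n[q_k]$ for some $k$, because classes of projections are compact elements. So again $\rho(p_j)\le\rho(q_k)$ on $T$. In both cases $p_j\precsim q_k\precsim b$. As $j$ was arbitrary, $a\precsim b$.

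(iv) By Propositions \ref{prop:comparison} and \ref{prop:rr0}(iv), $E$ identifies the Murray--von Neumann semigroup of $\M$ with $C(X,\R)_+$.
\end{proof}

\section{Uniformly small kernels for trivial and subtrivial bundles}\label{sec:trivial}
Our perturbations have the form $\delta(u+u^*)$ for a unitary $u$. The main technical tool says that, on average over the phase of $u$, such a perturbation leaves little spectral mass near zero. No relation between $u$ and the perturbed element is needed. The proof adapts Herman's lower bound for Lyapunov exponents \cite{He}. The subharmonicity it uses goes back to Brown \cite{Br}.

\begin{lemma}\label{lem:herman}
For $R,\varepsilon>0$ and $0<\delta\le1$ there is $t>0$ with the following property. If $\rho$ is a tracial state on a unital \Cs-algebra, $a$ is self-adjoint with $\|a\|\le R$, and $u$ is unitary, then
\[
\int_\T\rho\big(\chi_t(a+\delta(zu+\bar zu^*))\big)\,dz\le\varepsilon,
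\]
where $dz$ is normalised Haar measure.
\end{lemma}
\begin{proof}
Let $0<t\le1$. For $z\in\C$ put
\[
g(z)=\delta1+zua+\delta z^2u^2,\qquad Q(z)=g(z)^*g(z)+t^2,\qquad\psi(z)=\rho(\log Q(z)).
\]
The function $\psi$ is smooth. Since $\rho$ is tracial, $\partial_z\psi=\rho(Q^{-1}g^*g')$, and so
\[
\partial_{\bar z}\partial_z\psi=\rho\big(Q^{-1}(g')^*(1-gQ^{-1}g^*)g'\big)\ge0,
\]
because $gQ^{-1}g^*\le1$. Thus $\psi$ is subharmonic. For $z\in\T$ let $h_z=a+\delta(zu+\bar zu^*)$. Then $g(z)=zuh_z$, so $Q(z)=h_z^2+t^2$. The mean value inequality gives
\begin{equation}\label{eq:mean}
\int_\T\rho(\log(h_z^2+t^2))\,dz\ge\psi(0)\ge\log\delta^2.
\end{equation}
Put $\Lambda=(R+2)^2+1$. For $|s|\le R+2$ we have
\[
\log(s^2+t^2)\le\log\Lambda-\chi_t(s)\log\frac{\Lambda}{2t^2},
\]
as one checks separately for $|s|\le t$ and $|s|>t$. Combining this with \eqref{eq:mean} yields
\[
\int_\T\rho(\chi_t(h_z))\,dz\le\frac{\log(\Lambda/\delta^2)}{\log(\Lambda/(2t^2))}.
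\]
The right-hand side depends only on $R$, $\delta$ and $t$, and tends to $0$ as $t\downarrow0$.
\end{proof}

It remains to replace the average by a single unitary. Say that a tracially complete \Cs-algebra $(\M,T)$ \emph{splits off} a tracial von Neumann algebra $(M,\tau)$ if $\M$ contains commuting unital copies of $M$ and of a \Cs-algebra $A$ such that:
\begin{itemize}
\item $\rho(ac)=\rho(a)\tau(c)$ for all $\rho\in T$, $a\in A$ and $c\in M$;
\item the unit ball of $\mathrm{span}(AM)$ is $\|\cdot\|_{2,T}$-dense in the unit ball of $\M$.
\end{itemize}

\begin{example}\label{ex:split}\leavevmode
\begin{enumerate}[(i)]
\item $C_\sigma(X,M)$ splits off the constant copy of $M$, with $A=C(X)$. Indeed, a section $a$ is approximated by sums $\sum_jf_ja(x_j)$, where $(f_j)$ is a partition of unity.
\item Let $A$ and $B$ be unital \Cs-algebras with $T(A)\ne\emptyset$ and $T(B)=\{\tau\}$, and let $\M$ be the tracial completion of $A\otimes_{\min}B$. If $\rho$ is a tracial state and $a\in A_+$, then $\rho(a\otimes\cdot)$ is a positive trace on $B$, so it equals $\rho(a\otimes 1)\tau$. In particular $B\to\M$ preserves $2$-norms. By Kaplansky's density theorem and completeness, it induces an embedding of $\pi_\tau(B)''$ that commutes with the image of $A$. So $\M$ splits off $\pi_\tau(B)''$.
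\end{enumerate}
\end{example}

\begin{proposition}\label{prop:split}
Suppose that $(\M,T)$ splits off $(M,\tau)$, and let $D\subseteq M$ be a diffuse unital von Neumann subalgebra. Then $\M$ has uniformly small kernels, and the element $b$ in Definition \ref{def:small} can be chosen in $D$.
\end{proposition}
\begin{proof}
Fix a norm-compact $K\subseteq\M_\sa$, $\varepsilon>0$ and $0<\delta\le1$. Let $R>0$ bound the norms of the elements of $K$, and take $t$ from Lemma \ref{lem:herman}. Choose a real polynomial $P$ with $|P-\chi_t|\le\varepsilon$ on $[-R-2,R+2]$. There is $\kappa>0$ such that
\[
|\rho(P(y))-\rho(P(y'))|\le\kappa\|y-y'\|_{2,T}
\]
for all $\rho\in T$ and all $y,y'\in\M_\sa$ of norm at most $R+2$. Choose a finite set $K_0\subseteq\mathrm{span}(AM)$ of self-adjoint elements of norm at most $R$, such that every element of $K$ is within $\varepsilon/\kappa$ of $K_0$ in $\|\cdot\|_{2,T}$.

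For a unitary $u\in D$ write $h(a,u)=a+\delta(u+u^*)$. For $a\in K_0$, expanding $P$ gives a finite sum $P(h(a,u))=\sum_la_lw_l(u)$. Here the $a_l\in A$ do not depend on $u$, and each $w_l(u)$ is a fixed word in $u$, $u^*$ and elements of $M$. Therefore
\begin{equation}\label{eq:expand}
\rho\big(P(h(a,u))\big)=\sum_l\rho(a_l)\,\tau(w_l(u)),\qquad\rho\in T.
\end{equation}

Choose projections $e_1,\dots,e_n\in D$ of trace $1/n$ with sum $1$. Let $\mathbf u=\sum_jz_je_j$, where the $z_j$ are independent and uniformly distributed on $\T$. Changing one $z_j$ moves $\mathbf u$ by at most $2/n$ in $\|\cdot\|_1$. It therefore changes $\tau(w_l(\mathbf u))$ by at most $c_l/n$, where $c_l$ depends only on the word. By orthogonality of martingale differences, the variance of $\tau(w_l(\mathbf u))$ is at most $c_l^2/n$.

Only finitely many words occur, and $|\rho(a_l)|\le\|a_l\|$. So for large $n$, Chebyshev's inequality and \eqref{eq:expand} give one value $u$ of $\mathbf u$ such that
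\[
\rho\big(P(h(a,u))\big)<\mathbb E\,\rho\big(P(h(a,\mathbf u))\big)+\varepsilon,\qquad a\in K_0,\ \rho\in T.
\]
For every $z\in\T$, the random unitaries $\mathbf u$ and $z\mathbf u$ have the same law. By Fubini's theorem and Lemma \ref{lem:herman}, $\mathbb E\,\rho(\chi_t(h(a,\mathbf u)))\le\varepsilon$. Hence $\rho(P(h(a,u)))<3\varepsilon$ for $a\in K_0$, and so $\rho(P(h(a,u)))<4\varepsilon$ for $a\in K$. It follows that
\[
\nu_\rho\big(a+\delta(u+u^*)\big)\le\rho\big(\chi_t(h(a,u))\big)<5\varepsilon,\qquad a\in K,\ \rho\in T.
\]
Since $\|\delta(u+u^*)\|\le2\delta$, and $\varepsilon$ and $\delta$ were arbitrary, the proof is complete.
\end{proof}

The following theorem contains Theorems \ref{thm:A} and \ref{thm:D}.

\begin{theorem}\label{thm:main}
Each of the following has uniformly small kernels, and therefore satisfies the conclusions of Theorem \ref{thm:structure}.
\begin{enumerate}[(1)]
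\item A locally trivial \Ws-bundle whose fibres are \IIone{} factors.
\item A \Ws-bundle whose fibres are \IIone{} factors and whose base has property C.
\item A factorial subtrivial bundle determined by algebras $(N_x)_{x\in X}$ that contain a common diffuse unital von Neumann subalgebra.
\item The tracial completion of $A\otimes_{\min}B$, where $A$ and $B$ are unital, $T(A)\neq\emptyset$, $T(B)=\{\tau\}$, and $\pi_\tau(B)''$ is infinite dimensional.
\end{enumerate}
\end{theorem}
\begin{proof}
By Example \ref{ex:split}(i) and Proposition \ref{prop:split}, every trivial bundle with \IIone{} factor fibre has uniformly small kernels. Proposition \ref{prop:local} now gives (1). Taking the base to be a point shows that every \IIone{} factor has uniformly small kernels, so Proposition \ref{prop:C} gives (2).

For (3), apply Proposition \ref{prop:split} in the ambient trivial bundle, with $D$ the common subalgebra. The perturbation is a constant section with value in $D$, so it lies in the subtrivial bundle. For (4), $\pi_\tau(B)''$ is a \IIone{} factor, so Example \ref{ex:split}(ii) and Proposition \ref{prop:split} apply.
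\end{proof}

Applying comparison to $p,q$ and to $1-p,1-q$ removes all restrictions on $X$ and $M$ from the selection theorem \cite[Theorem 1.1]{FV}.

\begin{corollary}
Let $(M,\tau)$ be a \IIone{} factor and $X$ a compact Hausdorff space. If $p,q\colon X\to M$ are $\|\cdot\|_2$-continuous projection-valued maps with $\tau\circ p=\tau\circ q$, then there is a $\|\cdot\|_2$-continuous unitary-valued map $u\colon X\to M$ with $upu^*=q$.
\end{corollary}

\begin{example}
Let $A$ be a unital \Cs-algebra without finite dimensional representations, and suppose that $\partial_eT(A)$ is non-empty, compact and finite dimensional. Its tracial completion is a \Ws-bundle over $\partial_eT(A)$ whose fibres are the \IIone{} factors $\pi_\tau(A)''$ \cite[Theorem 3.37 and Proposition 3.23]{TC}. So Theorem \ref{thm:main}(2) applies, with no nuclearity assumption. By Theorem \ref{thm:main}(4), the conclusions (i)--(iii) of Theorem \ref{thm:structure} also hold for the tracial completion of $A\otimes_{\min}C^*_r(\mathbb F_2)$, for every unital $A$ with a tracial state.
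\end{example}

Two remarks indicate the scope of these results.

\begin{remark}
Neither of our two uniform properties implies the other. The bundle $C([0,1],M_2)$ has uniform spectral gap, but it does not have real rank zero. The bundle of \cite[Example 4.6]{Mo} lacks even uniform $w$-spectral gap, but it has uniformly small kernels by Theorem \ref{thm:main}(2). In particular, the failure of local triviality found in \cite{Mo} is not detected by traces or by the ordered $K_0$-group.
\end{remark}

\begin{remark}
We make no claim about arbitrary factorial tracially complete \Cs-algebras. Theorems \ref{thm:gap} and \ref{thm:main} do restrict where the trace problem can fail. If a bundle of \IIone{} factors has a trace that does not come from its base, then it is not locally trivial, it does not have uniform spectral gap, and its base does not have property C.
\end{remark}

\end{document}
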